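\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Ind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\hss$\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\SOP}{\mathrm{SOP}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\lk}[1]{\xrightarrow{\,#1\,}}
\numberwithin{equation}{section}

\title{$\mathrm{NSOP}_{n}$ theories are G-compact}
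\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an independence theorem over arbitrary sets at every level of Shelah's $\NSOP_n$ hierarchy, without assuming the existence axiom, and show that it characterizes $\NSOP_n$. We also show that every $\NSOP_n$ theory is G-compact, with Lascar strong types of diameter at most $2$. In contrast, we construct a theory without the strict order property that is not G-compact.
\end{abstract}

\maketitle

\section{Introduction}

Much of the study of unstable theories asks which parts of the theory of forking survive when stability is weakened. The answer can depend on the base. Over a model, every type has heirs and coheirs. Over an arbitrary set there may be no evident notion of a free extension, and types must be refined to Lascar strong types before one can hope to amalgamate them. The basic test of whether Lascar strong types are under control goes back to \cite{Las82}:

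\begin{definition}
The \emph{Lascar distance} $d_A(a,b)$ is the least $k$ for which there are $a=a_0,\ldots,a_k=b$ such that each pair $(a_i,a_{i+1})$ begins an $A$-indiscernible sequence. We write $a\equiv^L_A b$ if there is such a $k$. A theory is \emph{G-compact over $A$} if $\equiv^L_A$ is type-definable on tuples of every small length.
\end{definition}

Simple theories are G-compact, as a consequence of the independence theorem (\cite{KP97}, \cite{Kim98}). The first theory that is not G-compact was built from circular orders by Casanovas, Lascar, Pillay and Ziegler (\cite{CLPZ01}). Beyond simplicity, the main positive results assume a supply of generic objects over $A$. Some assume invariant measures (\cite{HKP}). Others assume the \emph{existence axiom}, that no type over $A$ forks over $A$: this gives G-compactness in $\mathrm{NIP}$ theories (\cite{HP11}), in $\mathrm{NTP}_2$ theories (\cite{BYC14}), and in $\NSOP_1$ theories (\cite{DKR22}). However, Mutchnik (\cite{Mut24}) showed that an $\NSOP_1$ theory can fail the existence axiom. So nonforking extensions over sets cannot be relied on at any level of the following hierarchy.

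\begin{definition}[\cite{She96}]
Let $n\geq 3$. A theory has $\SOP_n$ if there are a formula $\varphi(x,y)$ and tuples $a_t$, $t<\omega$, with $\models\varphi(a_s,a_t)$ for $s<t$, such that $\varphi$ has no directed $n$-cycle. Otherwise it is $\NSOP_n$.
\end{definition}

We have $\NSOP_3\subsetneq\NSOP_4\subsetneq\cdots\subsetneq\NSOP$, where $\NSOP$ is the class of theories without the strict order property. By \cite{Mut22a} and \cite{Che26}, $\NSOP_3=\NSOP_1$, so the bottom level has the theory of Kim-independence over models (\cite{KR20}). Work on independence at the higher levels has needed further hypotheses, such as a form of free amalgamation (see \cite{Mut22b}). Rzepecki (\cite{Rze}) left open whether $\NSOP_1$ implies G-compactness, and pointed out the difficulty of finding any $\NSOP$ theory that is not G-compact. The general problem is:

\begin{question}\label{mainquestion}
Is every $\NSOP_n$ theory G-compact? Is every $\NSOP$ theory G-compact?
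\end{question}

We answer both parts.

\begin{theorem}\label{gcompact}
Let $T$ be $\NSOP_n$ for some $n$, and let $A$ be any set. If $a\equiv^L_A b$, then $d_A(a,b)\leq 2$. In particular, $T$ is G-compact over every set.
\end{theorem}

\begin{theorem}\label{example}
There is an $\NSOP$ theory that is not G-compact over $\emptyset$.
\end{theorem}

As in simple theories, G-compactness comes with an independence theorem. The usual one amalgamates three types arranged in a triangle. At level $n$, the triangle becomes an $n$-gon.

\begin{definition}
Let $k\geq1$. A \emph{$k$-gon over $A$} is a sequence of pairs of tuples $(a_i,b_i)$, $i\in\mathbb{Z}/k\mathbb{Z}$, called its \emph{sides}, with $b_i\equiv^L_A a_{i+1}$ for all $i$. It \emph{closes} if there are $c_i$ with $c_ic_{i+1}\equiv^L_A a_ib_i$ for all $i$.
\end{definition}

\begin{theorem}\label{independence}
Let $n\geq3$. A theory is $\NSOP_n$ if and only if it has an automorphism-invariant relation $a\ind_A b$, defined over all small sets $A$, with the following properties.

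(a) Heirs: if $A$ is a model, then $a\ind_A b$ if and only if $\tp(a/Ab)$ is an heir of $\tp(a/A)$.

(b) Monotonicity: $a\ind_A b$ implies $a'\ind_A b'$ for subtuples $a'$ of $a$ and $b'$ of $b$.

(c) Existence and extension: $a\ind_A\emptyset$ always holds, and if $a\ind_A b$, then for every $c$ there is $a'\equiv_{Ab}a$ with $a'\ind_A bc$.

(d) The independence theorem: every $n$-gon over $A$ with $a_i\ind_A b_i$ for all $i$ closes.
\end{theorem}

The relation we construct does not depend on $n$. Like heir independence, it need not be symmetric. We also deduce that $G^{00}_A=G^{000}_A$ for groups definable in $\NSOP_n$ theories (Corollary \ref{groups}).

Our substitute for nonforking starts from the bounds in the fundamental order of Lascar and Poizat (\cite{LP79}), which exist over every set. We study them through a minimal left ideal in a compact semigroup of types. Such semigroups have been applied to Lascar strong types in \cite{KPR18}, and our setting is close to Hrushovski's core (\cite{Hru19}). The passage from an infinite spiral to a cycle in Lemma \ref{close} is the helix argument described in \cite{Mut26}, where it is traced to Malliaris. The new step is Proposition \ref{key}, which turns an obstruction to amalgamation in the semigroup into an invariant partial order with long chains. The example for Theorem \ref{example} is a blurred version of the circles of \cite{CLPZ01}. For the role of bounded cocycles and quasi-homomorphisms in failures of G-compactness, see \cite{CP12} and \cite{Hru20}.

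\section{Frames and colors}\label{frames}

We work in a monster model $\MM$ of a complete $L$-theory $T$. Tuples are small but may be infinite. Recall that $\equiv^L_A$ is the finest $A$-invariant equivalence relation with boundedly many classes. It is also the orbit relation of the group of \emph{Lascar strong automorphisms}, which is generated by the automorphisms fixing some model containing $A$.

The \emph{class} $\cl(q)$ of a type $q(z)$ over a model containing $A$ (possibly $\MM$) is the set of $L(A)$-formulas $\varphi(z,y)$ with an instance in $q$. Call $q$ \emph{lean over $A$} if no type in $z$ over a model containing $A$ has a strictly smaller class. The classes of lean types are the bounds of \cite{LP79}. Passing to an heir preserves the class, and restricting to a smaller model containing $A$ can only shrink it. So both operations preserve leanness.

For the rest of this section, name the elements of $A$ by constants, drop $A$ from the notation, and fix a small model $M$. Let $M^*$ be the expansion of $M$, in a language $L^*$, by a predicate for every finitary relation on $M$. We regard $\MM$ as the reduct of a monster model of $\mathrm{Th}(M^*)$. The \emph{color} $\col(c)$ of a tuple is its $L^*$-type. It determines $\tp(c/M)$. Types and automorphisms refer to $L$ unless we say otherwise, so automorphisms need not preserve colors.

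Let $\bm=(m)_{m\in M}$. A \emph{frame} is a tuple $b=(b_m)_{m\in M}$ with $b\equiv\bm$. We use variables $x=(x_m)_{m\in M}$ for frames, and write $b_m$, $x_m$ also when $m$ is a tuple from $M$. For a tuple $c$ and a frame $b$, put
\[
[c/b]=\{\varphi(z,m):\ \models\varphi(c,b_m)\}\in S_z(M).
\]
Let $E$ be the compact space of colors of frames, and let $S\subseteq S_x(M)$ be the set of types of frames over $M$.

Let $p(y)$ be a color, $b$ a frame and $c$ a tuple. A tuple $d$ is a \emph{$p$-copy in $b$ over $c$} if for each finite subtuple $y'$ of $y$, with corresponding subtuple $d'$ of $d$, and each $L^*$-formula $\theta(y',z)$,
\[
\models\theta(d',c)\iff D(y')\in p,\quad\text{where } D=\{m\in M^{y'}:\ \models\theta(b_m,c)\}.
\]
Copies exist, since finitely many of these conditions are met by a subtuple of $b$. The following can be read off from the definition.

(i) The color of $d$ depends only on $p$ and $w=\col(b)$. We denote it by $pw$. It has the same $L$-part as $p$. The map $p\mapsto pw$ is continuous and commutes with restriction to subtuples.

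(ii) The type of $dc$ depends only on $p$ and $q=[c/b]$. If $p=v\in E$, then $d$ is a frame, and we denote $[c/d]$ by $vq$. Explicitly,
\begin{equation}\label{action}
\varphi(z,m)\in vq\iff D_\varphi(x_m)\in v,\quad\text{where }D_\varphi=\{m':\varphi(z,m')\in q\}.
\end{equation}
The map $v\mapsto vq$ is continuous, and $q\mapsto vq$ commutes with restriction to subtuples of $z$.

(iii) For $v,w\in E$ we have $(pv)w=p(vw)$ and $(vw)q=v(wq)$.

So $E$ is a compact Hausdorff monoid, with identity $\col(\bm)$, in which the maps $v\mapsto vw$ are continuous.

\begin{fact}[\cite{Ell69}]
In such a monoid every nonempty closed subsemigroup contains an idempotent. There is a minimal left ideal $I$. It is closed, and $Ew=I$ for all $w\in I$. If $u\in I$ is idempotent, then $wu=w$ for all $w\in I$, and $uI$ is a group with identity $u$.
\end{fact}

Fix such an $I$.

\begin{lemma}\label{lean}
If $w\in I$ and $q_0\in S_z(M)$, then $wq_0$ is lean. Conversely, every lean $q\in S_z(M)$ satisfies $wq=q$ for some idempotent $w\in I$.
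\end{lemma}

\begin{proof}
For $q,q'\in S_z(M)$, we have $\cl(q')\subseteq\cl(q)$ if and only if $q'\in Eq$. One direction is clear from (\ref{action}). For the other, if $\cl(q')\subseteq\cl(q)$, then the formulas $D_\varphi(x_m)$, for $\varphi(z,m)\in q'$, are finitely satisfiable. They imply $x\equiv\bm$, and any completion $v$ has $vq=q'$.

Let $q=wq_0$ with $w\in I$, and suppose some type has class strictly contained in $\cl(q)$. Taking a global heir and restricting, we may assume it is a type over $M$, so it has the form $vq$. Choose $v'$ with $v'vw=w$. Then $q=v'vq$, so $\cl(q)\subseteq\cl(vq)$, a contradiction.

If $q$ is lean and $w\in I$, then $\cl(wq)=\cl(q)$, so $q=vwq$ for some $v$. Thus the closed subsemigroup $\{w\in I:wq=q\}$ is nonempty, and it contains an idempotent.
\end{proof}

Call a frame $b$ \emph{neutral} if $b\equiv^L\bm$. This depends only on $\tp(b/M)$, so we may speak of neutral elements of $S$ and of $E$. For frames $a,b$, the type $[a/b]$ is neutral exactly when $a\equiv^L b$.

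\begin{lemma}\label{neutral}
Every idempotent of $E$ is neutral. If $v\in E$ is neutral and $q\in S_z(M)$, then realizations of $q$ and of $vq$ are Lascar equivalent.
\end{lemma}

\begin{proof}
Let $b$ have idempotent color $v$. A pair of color $\col(\bm b)v$ has the same type as $\bm b$, and both its frames have color $v$. They are therefore Lascar equivalent, and so are $\bm$ and $b$.

Now let $v$ be neutral, let $c\models q$, and let $d$ be a $v$-copy in $\bm$ over $c$. Then $d$ has color $v$, so a Lascar strong automorphism sends $d$ to $\bm$. It sends $c$ to a realization of $[c/d]=vq$.
\end{proof}

For $w,w'\in E$ and $r\in S$, write $w\lk{r}w'$ if there are frames $a,b$ of colors $w,w'$ with $[a/b]=r$. We use three rules, where $v\in E$ is arbitrary.

(L1) If $w\lk{r}w'$, then $wv\lk{r}w'v$. (Take a pair of color $\col(ab)v$.)

(L2) If $w\lk{r}w'$, then $w\lk{vr}vw'$. (Replace $b$ by a $v$-copy in $b$ over $a$.)

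(L3) For all $w,r$ there is $w'$ with $w\lk{r}w'$. For fixed $r,w'$, the set of $w$ with $w\lk{r}w'$ is closed. (Use homogeneity and compactness.)

Let $u\in I$ be any idempotent, let $\Gamma=uI$, and put $\pi(w)=uwu\in\Gamma$ for $w\in E$. For a frame $b$, write $\pi(b)$ for $\pi(\col(b))$. Applying (L1) with $u$ and then (L2) with $\pi(w')^{-1}$ gives
\begin{equation}\label{normalize}
w\lk{r}w'\quad\Longrightarrow\quad wu\lk{\pi(w')^{-1}r}u.
\end{equation}

Call a tuple $P$ \emph{balanced} if $\col(P)u=\col(P)$. This is preserved by increasing unions. Any tuple $P$ can be \emph{rebalanced}, that is, replaced by one of color $\col(P)u$. This preserves its type and the colors of its balanced subtuples, including the frames with colors in $I$. After applying an $L^*$-automorphism, we may assume that one given balanced subtuple has not moved.

\begin{lemma}\label{extension}
Let $P$ be balanced, and let $w\lk{r}u$ with $w\in I$. There is a frame $a$ of color $w$ such that $aP$ is balanced and $[a/b]=\col(b)r$ for every frame $b$ that is a subtuple of $P$. Moreover, $\tp(aP)$ can be chosen to depend only on $r$ and $\col(P)$.
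\end{lemma}

\begin{proof}
Let $a_0,b_0$ witness $w\lk{r}u$, let $p=\col(P)$, and let $P_0$ be a $p$-copy in $b_0$ over $a_0$. Then $P_0$ has color $pu=p$. By (ii), $\tp(a_0P_0)$ depends only on $r$ and $p$, and is as required. Rebalance $a_0P_0$, and then move $P_0$ to $P$ by an $L^*$-automorphism.
\end{proof}

\section{The independence theorem}

Until the proof of Theorem \ref{independence}, assume that $T$ is $\NSOP_n$ for some $n\geq3$. We keep the notation of Section \ref{frames}.

\begin{lemma}\label{noorder}
An automorphism-invariant strict partial order on tuples of a fixed length cannot have chains of every small ordinal length.
\end{lemma}

\begin{proof}
Let $(P_t)$ be a sufficiently long chain. By the Erd\H{o}s--Rado theorem there is an indiscernible sequence whose increasing pairs have type $p=\tp(P_sP_t)$ for some $s<t$. By invariance, $p$ has no $n$-cycle. By compactness, some formula of $p$ has none, and that formula witnesses $\SOP_n$.
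\end{proof}

\begin{prop}\label{key}
There is an idempotent $e\in I$ such that $e\lk{er}e$ for every neutral $r\in S$.
\end{prop}

\begin{proof}
Start with any idempotent $u\in I$. The group $\Gamma=uI$ acts on the set $uS$. For $w\in I$, let
\[
X_w=\{r\in uS: w\lk{r}u\},
\]
and let $\mathcal{X}$ be the set of maximal members of $\{X_w:w\in I\}$. By (L3), compactness of $I$ and Zorn's lemma, each $X_w$ is contained in a member of $\mathcal{X}$. By (L1) and (L2), $\gamma X_w=X_{w\gamma^{-1}}$ for $\gamma\in\Gamma$. So $\Gamma$ permutes $\mathcal{X}$. Let $H$ be the kernel of this action on $\mathcal{X}$.

\begin{claim}\label{kernel}
Let $\kappa\in\Gamma$ and $r_0\in S$. If $u\lk{r_0}u$ and $\kappa\lk{r_0}u$, then $\kappa\in H$.
\end{claim}

\begin{proof}
Suppose $\kappa\notin H$. For $X\in\mathcal{X}$ choose $w_X\in I$ with $X=X_{w_X}$. For an arbitrary small ordinal $\lambda$, we construct tuples $P_t$, $t<\lambda$, each consisting of frames
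\[
d_t,\qquad a_t^{X,r},\qquad b_t^{X,r,r'}\qquad(X\in\mathcal{X},\ r,r'\in X).
\]
Call $d_t$ and the $b_t^{X,r,r'}$ the \emph{marked} frames. We require that each $P_{\leq t}$ is balanced, that marked frames have color $u$, and that:

(1) there is $d'_t$ of color $\kappa$ with $d'_tP_{<t}\equiv d_tP_{<t}$;

(2) $[a_t^{X,r}/c]=r$ for every marked frame $c$ of $P_{<t}$;

(3) $[a_t^{X,r}/b_t^{X,r,r'}]=r'$.

At stage $t$, apply Lemma \ref{extension} over $P_{<t}$ to $u\lk{r_0}u$ to get $d_t$, and to $\kappa\lk{r_0}u$ to get $d_t'$. The last sentence of that lemma gives (1). Starting from $d_tP_{<t}$, add the frames $a_t^{X,r}$ one at a time, applying the lemma to $w_X\lk{r}u$. This gives (2), since $ur=r$. As $a_t^{X,r}$ has color $w_X$ and $w_X\lk{r'}u$, we can then choose frames of color $u$ satisfying (3). Finally, rebalance $P_{\leq t}$ without moving $P_{<t}$.

Call a tuple of frames indexed like $P_t$ \emph{flat} if $\pi(c)\in H$ for each of its marked frames $c$. Put
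\[
B(P)=\{f\in\mathrm{Aut}(\MM): f(P)\text{ is flat}\}.
\]
Since $B(gP)=B(P)g^{-1}$, the relation $B(P)\supsetneq B(P')$ is an automorphism-invariant strict partial order. We show that $B(P_s)\supsetneq B(P_t)$ for $s<t$, contradicting Lemma \ref{noorder}.

Let $f\in B(P_t)$. Fix $X\in\mathcal{X}$ and $r\in X$. Let $w=\col(fa_t^{X,r})u$, and choose $X'\in\mathcal{X}$ containing $X_w$. For $r'\in X$, condition (3) and (\ref{normalize}) give
\[
\pi(fb_t^{X,r,r'})^{-1}r'\in X'.
\]
By flatness $\pi(fb_t^{X,r,r'})\in H$, and $H$ preserves $X'$, so $r'\in X'$. Thus $X\subseteq X'$, and $X=X'$ by maximality. Now let $c$ be a marked frame of $P_s$. By (2) and (\ref{normalize}), $\pi(fc)^{-1}r\in X_w\subseteq X$. As $r$ was arbitrary, $\pi(fc)^{-1}X\subseteq X$, and equality holds by maximality. As $X$ was arbitrary, $\pi(fc)\in H$. So $f\in B(P_s)$.

For strictness, (1) gives an automorphism $f$ that fixes $P_{<t}$ and sends $d_t$ to $d_t'$. Then $f(P_s)=P_s$ is flat. But $f(P_t)$ is not, since $\pi(d'_t)=\kappa$.
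\end{proof}

\begin{claim}\label{invariant}
If $a\equiv^L b$ are frames, then $\pi(a)\pi(b)^{-1}\in H$.
\end{claim}

\begin{proof}
The condition $\pi(a)\pi(b)^{-1}\in H$ defines an equivalence relation on frames with at most $|\Gamma|$ classes. It suffices to show that it is invariant.

Let $ab\equiv a'b'$, and put $\delta=\pi(a)\pi(b)^{-1}$ and $\delta'=\pi(a')\pi(b')^{-1}$. Replace $a$ by a $u$-copy in $a$ over $b$, and $a'$ by a $u$-copy in $a'$ over $b'$. This does not change $\delta$ or $\delta'$, and by (ii) we still have $[a/b]=[a'/b']$. Call this type $r$. Now $u\,\col(a)=\col(a)$, so (L2) with $u$, followed by (L1) with $\pi(b)^{-1}$, gives $\delta\lk{ur}u$. Likewise $\delta'\lk{ur}u$. Apply (L1) with $\delta^{-1}$ and (L2) with $\delta$ to both, obtaining
\[
u\lk{\delta r}u,\qquad \delta'\delta^{-1}\lk{\delta r}u.
\]
By Claim \ref{kernel}, $\delta'\delta^{-1}\in H$. So $\delta\in H$ if and only if $\delta'\in H$.
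\end{proof}

Choose $w\in I$ with $X_w\in\mathcal{X}$, and put $e=w(uw)^{-1}$. Then $X_e\in\mathcal{X}$ and $ue=u$. So $\pi(e)=u$ and $e^2=eue=eu=e$. Let $r\in S$ be neutral, and choose $w'$ with $e\lk{r}w'$. By Claim \ref{invariant}, $\pi(w')\in H$. By (\ref{normalize}), $\pi(w')^{-1}r\in X_e$. Since $H$ preserves $X_e$, we get $ur\in X_e$, that is, $e\lk{ur}u$. Applying (L2) with $e$ gives $e\lk{er}e$.
\end{proof}

From now on we take $u=e$, so $\Gamma=eI$. Say that a $k$-gon $(a_i,b_i)_i$ over $A$ \emph{unwinds} if there are tuples $c^i_t$, for $i\in\mathbb{Z}/k\mathbb{Z}$ and $t<\omega$, such that
\[
c^i_tc^{i+1}_s\equiv^L_A a_ib_i\quad\text{whenever }s<t.
\]

\begin{prop}\label{unwind}
Let $(a_i,b_i)_i$ be a $k$-gon, $k\geq1$. Suppose that each $b_i$ lies in $M$, each $\tp(a_i/M)$ is lean, and $e\,\tp(a_0/M)=\tp(a_0/M)$. Then the $k$-gon unwinds.
\end{prop}

\begin{proof}
By Lemma \ref{lean}, choose idempotents $w_i\in I$ fixing $\tp(a_i/M)$, with $w_0=e$. Since $a_i\equiv^L b_{i-1}$, there is a neutral frame $\tilde a_i$ whose subtuple indexed by $b_{i-1}$ is $a_i$. Put $q_i=w_i\tp(\tilde a_i/M)$. Then $w_iq_i=q_i$, the type $q_i$ is neutral by Lemma \ref{neutral}, and its restriction to $x_{b_{i-1}}$ is $\tp(a_i/M)$.

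We find neutral $v_i\in I$, and $r_i\in S$, such that for all $i\in\mathbb{Z}/k\mathbb{Z}$,
\begin{equation}\label{colors}
v_i\lk{r_i}e\qquad\text{and}\qquad v_{i+1}r_i=q_i.
\end{equation}
If $k=1$, take $v_0=e$ and $r_0=q_0$, using Proposition \ref{key}.

Let $k\geq2$. Put $v_2=w_1$, and proceed through $i=2,\ldots,k$, reading indices modulo $k$. Given a neutral $v_i\in I$, by (L3) and (\ref{normalize}) there is $\gamma\in\Gamma$ with $v_i\lk{\gamma^{-1}q_i}e$. Put $r_i=\gamma^{-1}q_i$ and $v_{i+1}=w_i\gamma$. Then $v_{i+1}r_i=w_ieq_i=q_i$. By (L2), $v_i\lk{q_i}v_{i+1}$, so $v_{i+1}$ is neutral. The last step defines $v_1$, and $v_1\in\Gamma$ because $w_0=e$.

It remains to treat $i=1$. Put $r_1=eq_1$, so that $v_2r_1=q_1$. The type $v_1q_1$ is neutral and is fixed by $e$, so $e\lk{v_1q_1}e$ by Proposition \ref{key}. Applying (L2) with $v_1^{-1}$ and (L1) with $v_1$ gives $v_1\lk{r_1}e$. This proves (\ref{colors}).

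Now use Lemma \ref{extension} repeatedly, in increasing order of $t$, to choose frames $F^i_t$ of color $v_i$ with $[F^i_t/F^{i+1}_s]=v_{i+1}r_i=q_i$ for $s<t$. Let $c^i_t$ be the subtuple of $F^i_t$ indexed by $b_{i-1}$. Fix $s<t$. Since $F^{i+1}_s$ is neutral, a Lascar strong automorphism sends it to $\bm$. That automorphism sends $c^{i+1}_s$ to $b_i$, and $c^i_t$ to a realization of $\tp(a_i/M)$. So $c^i_tc^{i+1}_s\equiv^L a_ib_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gcompact}]
Let $a\equiv^L_A b$, choose $M\supseteq Aab$, and let $c\models e\,\tp(a/M)$. By Lemma \ref{neutral}, $c\equiv^L_A a\equiv^L_A b$. So $(c,a)$ and $(c,b)$ are $1$-gons, and they unwind by Proposition \ref{unwind}. By Ramsey's theorem and compactness, each of $(a,c)$ and $(b,c)$ begins an $A$-indiscernible sequence. Beginning an indiscernible sequence is a symmetric, type-definable condition. Hence $d_A(a,b)\leq2$, and $\equiv^L_A$ is type-definable.
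\end{proof}

We next remove the dependence on $M$ and $e$.

\begin{definition}\label{relation}
A pair $(a,b)$ is \emph{lean over $A$} if $\tp(a/Ab)$ has a global extension that is lean over $A$. A pair $(a,b)$ of finite tuples is \emph{flexible over $A$} if, for all $k\geq1$, every $k$-gon of finite tuples over $A$ with one side $(a,b)$ and all other sides lean unwinds. A global type $\mathfrak{p}$ is \emph{$A$-free} if it is lean over $A$, and $(a',b)$ is flexible over $A$ whenever $b$ is finite and $a'$ is a finite tuple from a realization of $\mathfrak{p}|_{Ab}$. We write $a\ind_A b$ if $\tp(a/Ab)$ has an $A$-free global extension.
\end{definition}

\begin{lemma}\label{existence}
For all $a$ and $A$, there is an $A$-free global type containing $z\equiv^L_A a$.
\end{lemma}

\begin{proof}
Let $M\supseteq Aa$ be a small model that realizes every Lascar strong type of a finite tuple over $A$. Choose $e$ for this $M$, and let $a^M\models e\,\tp(a/M)$. Then $a^M\equiv^L_A a$, and $\tp(a^M/M)$ is lean.

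We check that $(a_0,b_0)$ is flexible for finite $a_0$ from $a^M$ and $b_0$ from $M$. Consider a $k$-gon of finite tuples whose other sides $(a_i,b_i)$ are lean. We may replace each of these by a Lascar equivalent pair. First arrange that $b_i$ lies in $M$. Let $\mathfrak{q}$ be a lean global extension of $\tp(a_i/Ab_i)$. After conjugating $\mathfrak{q}$ over $Ab_i$, we may assume that $a_i\models\mathfrak{q}|_{M'}$ for some small model $M'\supseteq Ab_i$. Replace $a_i$ by a realization of $\mathfrak{q}|_{MM'}$. Now $\tp(a_i/M)$ is lean, and Proposition \ref{unwind} applies.

There are boundedly many classes, so one class $\beta$ equals $\cl(\tp(a^M/M))$ for cofinally many small $M$. Consider the following conditions on $z$: that $z\equiv^L_A a$; that $z$ satisfies no instance over $\MM$ of a formula outside $\beta$; and that $(z',b)$ is flexible for all finite $z'$ from $z$ and $b$ from $\MM$. Given the first condition, the possible other sides of a polygon with side $(z',b)$ do not depend on $z$. For each choice of them, unwinding is a type-definable condition on $z'$, by Theorem \ref{gcompact}. So the conditions form a partial type over $\MM$. Every finite part of it is satisfied by a suitable $a^M$, and any completion is $A$-free.
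\end{proof}

\begin{lemma}\label{close}
Let $k\geq n$. A $k$-gon over $A$ closes if $a_0\ind_A b_0$ and its other sides are lean.
\end{lemma}

\begin{proof}
By Lemma \ref{lean}, leanness passes to subtuples. So by compactness and Theorem \ref{gcompact} we may assume that all tuples are finite. The $k$-gon then unwinds, with witnesses $c^i_t$. Let $\varphi_i(x,y)$ be a finite conjunction of formulas from the partial type $xy\equiv^L_A a_ib_i$, and put
\[
R(\bar x,\bar y)=\bigwedge_{i}\varphi_i(y^i,x^{i+1}).
\]
Then $R(\bar c_s,\bar c_t)$ holds for $s<t$. Since $T$ is $\NSOP_k$, also for formulas with parameters, there are $\bar d_j$, $j\in\mathbb{Z}/k\mathbb{Z}$, with $R(\bar d_j,\bar d_{j+1})$ for all $j$. The tuples $c_i=d^i_{-i}$ satisfy $\varphi_i(c_i,c_{i+1})$ for all $i$. We conclude by compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{independence}]
Let $T$ be $\NSOP_n$, and let $\ind$ be as in Definition \ref{relation}. Invariance and extension are immediate, and monotonicity holds because leanness passes to subtuples. Existence is Lemma \ref{existence}, and (d) follows from Lemma \ref{close}.

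For (a), let $A$ be a model. The class of an extension of $p\in S_z(A)$ contains $\cl(p)$, with equality exactly for heirs. So the lean types are the heirs, and it suffices to show that every $k$-gon with lean sides unwinds. Extend each $\tp(b_i/Aa_i)$ to a global type $\mathfrak{q}_i$ finitely satisfiable in $A$. For $s$ in a finite interval, choose by downward induction
\[
c^{i+1}_s\models\mathfrak{q}_i|_{A\cup\{c^j_t\,:\,t>s,\ j\in\mathbb{Z}/k\mathbb{Z}\}}.
\]
We have $c^i_t\equiv_A b_{i-1}\equiv_A a_i$, so invariance of $\mathfrak{q}_i$ gives $c^i_tc^{i+1}_s\equiv_A a_ib_i$ for $s<t$. Over a model, $\equiv_A$ and $\equiv^L_A$ agree. So the $k$-gon unwinds, by compactness.

Conversely, let $T$ be any theory with a relation satisfying (a) and (d), and let $\varphi$ have an infinite chain. In a Skolemization, take an indiscernible $\varphi$-chain $(a_t)_{t<\omega+2}$, and let $M$ be the Skolem hull of its first $\omega$ terms. Then $a_\omega\equiv_M a_{\omega+1}$, and $\tp(a_\omega/Ma_{\omega+1})$ is finitely satisfiable in $M$. By (a), $a_{\omega+1}\ind_M a_\omega$. By (d), the $n$-gon with every side equal to $(a_{\omega+1},a_\omega)$ closes. This gives an $n$-cycle for $\varphi$.
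\end{proof}

\section{The construction}

We now prove Theorem \ref{example}. Fix an even integer $\ell\geq6$. Let $C=\mathbb{R}/\ell\mathbb{Z}$, and write $|c|$ for the distance from $c\in C$ to $0$. A \emph{quasi-cocycle} on a set $X$ is a function $F$ from $X^2$ to $C$, or to $\mathbb{R}$, such that
\[
F(x,x)=0,\qquad F(y,x)=-F(x,y),\qquad |F(x,y)+F(y,z)+F(z,x)|\leq1.
\]
An invariant $C$-valued quasi-cocycle will give lower bounds on Lascar distance. To avoid defining an order, we put only finite approximations of $F$ in the language. Certain pairs are allowed a larger error, which keeps quantifiers from recovering exact inequalities about $F$.

Every $C$-valued quasi-cocycle lifts to a real one. Indeed, fix $o\in X$ and write
\begin{equation}\label{lift}
F(x,y)=F(o,y)-F(o,x)+c(x,y)\pmod\ell,\qquad c(x,y)\in[-1,1].
\end{equation}
The sum of $c$ around a triangle has absolute value at most $3$ and is congruent to the sum of $F$. So $c$ is a real quasi-cocycle. If $h(x)\in\mathbb{R}$ lifts $F(o,x)$, then $h(y)-h(x)+c(x,y)$ is the required lift.

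\begin{lemma}\label{onepoint}
Let $F$ be a $C$-valued quasi-cocycle on $X$, let $Y\subseteq X$ be finite and nonempty, and let $0\leq\rho\leq\frac14$. Suppose $\alpha:Y\to C$ satisfies $|\alpha(x)+F(x,y)-\alpha(y)|\leq1+2\rho$ for $x,y\in Y$. Then $F$ extends to a quasi-cocycle on $X$ and a new point $z$, with $|F(z,y)-\alpha(y)|\leq\rho$ for $y\in Y$.
\end{lemma}

\begin{proof}
Take a real lift $\tilde F$, a point $y_0\in Y$, and a lift $t_{y_0}$ of $\alpha(y_0)$. Let $t_y$ be the lift of $\alpha(y)$ within $1+2\rho$ of $t_{y_0}+\tilde F(y_0,y)$. Then $|t_x+\tilde F(x,y)-t_y|\leq3+4\rho$. Since $\ell>4+6\rho$, the hypothesis improves this bound to $1+2\rho$.

Put $D(x,x)=0$, and $D(x,y)=\tilde F(x,y)+1$ for $x\neq y$. Then $D$ satisfies the triangle inequality. As in the usual one-point extension of a metric, define
\[
\tilde F(z,x)=\min_{y\in Y}\bigl(t_y+\rho+D(y,x)\bigr).
\]
We have $\tilde F(z,x')\leq\tilde F(z,x)+\tilde F(x,x')+1$ for all $x,x'\in X$, so the extension is a quasi-cocycle. For $x\in Y$, each term in the minimum is at least $t_x-\rho$, and the term $y=x$ equals $t_x+\rho$.
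\end{proof}

Let $\delta_k=10^{-3(k+1)}$, and let $C_k=\delta_k\mathbb{Z}/\ell\mathbb{Z}$, a finite subgroup of $C$. The language $\mathcal{L}_\ell$ has binary relations written $v_k(x,y)=c$, for $k<\omega$ and $c\in C_k$, and unary functions $f_{k,i}$, for $i\leq k<\omega$. The elements $f_{k,i}(z)$ are the \emph{$k$-parents} of $z$. A \emph{parent} is a $k$-parent for some $k$. Call an $\mathcal{L}_\ell$-structure $X$, whose functions we allow to be partial, \emph{admissible} if:

(A1) Each $v_k$ is a function $X^2\to C_k$ with $v_k(x,x)=0$ and $v_k(y,x)=-v_k(x,y)$. The parent relation has no loops or directed cycles.

(A2) The \emph{$k$th step} $|v_{k+1}(x,y)-v_k(x,y)|$ is at most $10\delta_k$. It is at most $\delta_k$ unless one of $x,y$ is a $k$-parent of the other.

(A3) The limit $F=\lim_k v_k$ is a quasi-cocycle.

(A4) If $x$ and $y$ are $k$-parents of $z$, then
\begin{equation}\label{cap}
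|v_k(z,x)+v_{k+1}(x,y)+v_k(y,z)|\leq1+15\delta_k.
\end{equation}

By (A2), $|F-v_k|\leq11\delta_k$ and $|F-v_{k+1}|\leq\delta_k$. On pairs whose $k$th step is at most $\delta_k$, we therefore have $|F-v_k|\leq2\delta_k$. Given (A2), condition (A3) says that for all $k$ the triangle sums of $v_k$ are at most $1+33\delta_k$ in absolute value. So admissibility of total structures is expressed by universal sentences. Conditions (A1)--(A3) also imply:

($*$) The inequality (\ref{cap}) holds for any $x,y,z$ such that $|F-v_k|\leq3\delta_k$ on at least one of the pairs $(z,x)$, $(z,y)$.

To define $v_k(x,y)$ by \emph{rounding} means to choose a point of $C_k$ nearest to $F(x,y)$, respecting antisymmetry. The $k$th step between two rounded values is at most $\delta_k$.

Every nonempty admissible structure extends to a total one. Fix a point $o$, and add points $o_j$, $j<\omega$, which $F$ treats as copies of $o$. Define the new values of $v_k$ by rounding. Let every function send $o_j$ to $o_{j+1}$. For an old point $z$, set each undefined $f_{k,i}(z)$ equal to an existing $k$-parent of $z$, or to $o_0$ if there is none. The only new instances of (A4) have $x=y$, and these are trivial.

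A \emph{request} in $X$ consists of a finite nonempty $Y\subseteq X$, an integer $N\geq|Y|$, maps $\alpha_k:Y\to C_k$ for $k\leq N$, and a partial map $g$ from $\{(k,i):i\leq k<N\}$ to $Y$. For $k<N$ let $Y_k$ be the set of values $g(k,i)$, and let $Y_N=Y$. The request is \emph{legal} if:

(R1) For $k<N$ and $y\in Y$, the quantity $|\alpha_{k+1}(y)-\alpha_k(y)|$ is at most $10\delta_k$, and is at most $\delta_k$ unless $y\in Y_k$.

(R2) For $k\leq N$ and $x,y\in Y_k$, we have $|\alpha_k(x)+v_{k+1}(x,y)-\alpha_k(y)|\leq1+15\delta_k$.

A point $z\notin Y$ \emph{meets} the request if $v_k(z,y)=\alpha_k(y)$ and $f_{k,i}(z)=g(k,i)$ whenever the right-hand sides are defined.

\begin{lemma}\label{request}
A legal request in a total admissible structure $X$ is met in a total admissible extension $X\cup\{z\}$.
\end{lemma}

\begin{proof}
By (R2) for $k=N$, Lemma \ref{onepoint} applies with $\alpha=\alpha_N$ and $\rho=8\delta_N$. Extend $F$ accordingly. Use the requested values of $v_k(z,y)$, and define all other new values by rounding. Use the requested values of $f_{k,i}(z)$, and let the $N$-parents of $z$ be exactly the points of $Y$. Define the remaining function values so that the set of $k$-parents of $z$ is $Y_k$ if $k<N$ and $Y_k\neq\emptyset$, and is a single point of $Y$ for all other $k\neq N$.

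Conditions (A1) and (A3) are clear, and (A4) follows from (R2). For $y\in Y$, the steps of $(z,y)$ below $N$ satisfy (A2) by (R1). The $N$th step is at most $9\delta_N$, which is allowed because $y$ is an $N$-parent of $z$. All other new steps are between rounded values.
\end{proof}

Let $T_\ell$ be the theory of nonempty total admissible structures in which every legal request is met. By Lemma \ref{request} and a chain argument, every admissible structure extends to a model of $T_\ell$.

\begin{lemma}\label{qe}
The theory $T_\ell$ is complete and eliminates quantifiers.
\end{lemma}

\begin{proof}
Let $X$ be a common substructure, possibly empty, of models $B$ and $B'$. It suffices to show that every quantifier-free formula over $X$ with a solution in $B$ has one in $B'$. For finite $D\subseteq B$, an \emph{$N$-embedding} is an injection $D\to B'$ that fixes $D\cap X$, preserves $v_k$ for $k\leq N$, and preserves the equations $f_{k,i}(z)=y$, $k<N$, that hold between points of $D$. Taking $D$ to contain the values of all subterms of a formula, we see that it is enough to find $N$-embeddings for all $D$ and $N$.

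We use induction on $|D\setminus X|$, the case $D\subseteq X$ being trivial. By (A1), and since $X$ is closed under parents, some $z\in D\setminus X$ is not a parent of any point of $D$. Let $Y=D\setminus\{z\}$. If $Y$ is empty, any map will do. Otherwise we may assume $N\geq|Y|$. Consider the request with $\alpha_k(y)=v_k(z,y)$, and with $g(k,i)=f_{k,i}(z)$ whenever this lies in $Y$.

Condition (R1) follows from (A2) and the choice of $z$. Condition (R2) follows from (A4), except when $k=N$ and one of $x,y$ is not an $N$-parent of $z$. In that case the $N$th step of the corresponding pair is at most $\delta_N$, and ($*$) applies. So the request is legal. By induction there is an $(N+1)$-embedding of $Y$. It carries the request to a legal request in $B'$. Send $z$ to a point meeting that request.
\end{proof}

\begin{lemma}\label{cycles}
Let $(a_t)_{t<\omega}$ be an indiscernible sequence of finite tuples in a model of $T_\ell$, with $\models\varphi(a_0,a_1)$. Then $\varphi$ has an $n$-cycle for all sufficiently large $n$.
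\end{lemma}

\begin{proof}
We may assume that $\varphi$ is quantifier-free. Lengthening the tuples, and extracting a new indiscernible sequence if necessary, we may also assume that $a_0a_1$ contains the values of all subterms of $\varphi(a_0,a_1)$, and that some entry $o$ of $a_t$ does not depend on $t$. Choose $N\geq3|a_0|$ larger than every index $k$ in $\varphi$, and let $n\geq2/\delta_N$.

Let $K$ be the set of entries that do not depend on $t$, and let $A_t$ be the set of the other entries of $a_t$. By indiscernibility these sets are pairwise disjoint, and no point of $A_t$ is a parent of a point of $K\cup A_s$ for $s\neq t$. Let $D=K\cup A_0\cup\cdots\cup A_{n-1}$. Let $\sigma$ be the permutation of $D$ that sends $a_t$ to $a_{t+1}$, with indices modulo $n$. With $c$ as in (\ref{lift}), put
\[
F'(x,y)=F(o,y)-F(o,x)+\frac1n\sum_{j<n}c(\sigma^jx,\sigma^jy)\pmod\ell.
\]
This is a $\sigma$-invariant quasi-cocycle on $D$, equal to $F$ on each $K\cup A_t$. For $x\in A_0$ and $y\in A_1$, all terms of the sum except possibly one equal $c(x,y)$. So $|F'(x,y)-F(x,y)|\leq2/n\leq\delta_N$.

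We define a new partial structure on $D$. On each $K\cup A_t$, let $v'_k=v_k$ for all $k$. For $x\in A_0$, $y\in A_1$ and $t<n$, call $(\sigma^tx,\sigma^ty)$ and its reverse \emph{neighboring pairs}, and put $v'_k(\sigma^tx,\sigma^ty)=v_k(x,y)$ for $k\leq N$, extending antisymmetrically. Define all other values by rounding $F'$. On neighboring pairs we then have
\begin{equation}\label{near}
|F'-v'_N|\leq3\delta_N.
\end{equation}
For $k\neq N$, keep the values $f_{k,i}(z)$ that lie in $D$. Let the new $N$-parents of $z$ be its old $N$-parents in $D$, together with, if $z\in A_t$, its neighbors in the sets $A_s$ with $0\leq s<t$. There are at most $3|a_0|$ of these, so the functions $f_{N,i}$ can list them.

This structure is admissible. The added parent relations go to sets $A_s$ of smaller index, so they create no cycles. Condition (A2) is inherited within each $K\cup A_t$, and for the steps below $N$ of neighboring pairs. The $N$th step of a neighboring pair is at most $4\delta_N$ by (\ref{near}), and one of its points is an $N$-parent of the other. All other steps are between rounded values. The limit of the $v_k'$ is $F'$, giving (A3). An instance of (A4) within one $K\cup A_t$ is inherited. Any other instance has $k=N$ and involves a neighboring pair at $z$, so it follows from (\ref{near}) and ($*$).

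Extend this structure to a model of $T_\ell$. There $\varphi(a_t,a_{t+1})$ holds for all $t$ modulo $n$, and we are done by completeness.
\end{proof}

\begin{lemma}\label{distance}
In a model of $T_\ell$ there are points $a_\ell\equiv^L b_\ell$ with $d_\emptyset(a_\ell,b_\ell)\geq\ell/4$.
\end{lemma}

\begin{proof}
Let $h(s)=(\lfloor s\rfloor+\lceil s\rceil)/2$. On $\mathbb{R}\times\omega$, put $v_k((x,i),(y,j))=h(y-x)\bmod\ell$ for all $k$, and let every function send $(x,i)$ to $(x,i+1)$. The function $h$ is odd, and $|h(s)-s|<\frac12$. So triangle sums of $h$ are multiples of $\frac12$ of absolute value less than $\frac32$. Hence the structure is admissible. Extend it to a model of $T_\ell$.

If $x_0<x_1<\cdots<x_0+1$, then the points $(x_t,0)$ form an indiscernible sequence, by Lemma \ref{qe}. So all points $(x,0)$ are Lascar equivalent. Take $a_\ell=(0,0)$ and $b_\ell=(\ell/2,0)$, so that $|F(a_\ell,b_\ell)|=\ell/2$.

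If $x,y,z$ begin any indiscernible sequence, then $F(x,y)=F(y,z)=F(x,z)$, so $|F(x,y)|\leq1$. By induction, $d_\emptyset(x,y)\leq d$ implies $|F(x,y)|\leq2d$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $T^\circ$ be the disjoint union of the theories $T_\ell$, with one sort for each even $\ell\geq6$. It is complete and eliminates quantifiers. Let $(a_t)$ be indiscernible, with $\models\varphi(a_0,a_1)$. Then $\varphi$ follows from a finite conjunction of formulas true of $(a_0,a_1)$, one from each of finitely many sorts. Applying Lemma \ref{cycles} in each of these sorts, with the same large $n$, gives a cycle for $\varphi$. A definable strict partial order with an infinite chain would contradict this, after its parameters are absorbed into the tuples. So $T^\circ$ is $\NSOP$.

Let $a=(a_\ell)_\ell$ and $b=(b_\ell)_\ell$, as in Lemma \ref{distance}. Corresponding finite subtuples of $a$ and $b$ are Lascar equivalent, since we can change one sort at a time. But $d_\emptyset(a,b)\geq\ell/4$ for all $\ell$, so $a\not\equiv^L b$. Thus $\equiv^L$ is not type-definable.
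\end{proof}

This completes the answer to Question \ref{mainquestion}.

\section{Quantitative results}

The bound $2$ in Theorem \ref{gcompact} is optimal, even for stable theories. In an infinite set with a fixed-point-free involution, a point and its image are Lascar equivalent but do not begin an indiscernible sequence.

For groups, the bound gives a statement of Bogolyubov--F{\o}lner type with no amenability assumption. Recall that $G^{00}_A$ and $G^{000}_A$ are the smallest subgroups of bounded index that are, respectively, type-definable and invariant over $A$.

\begin{cor}\label{groups}
Let $G$ be a group definable over $A$ in a theory that is $\NSOP_n$ for some $n$. Then $G^{00}_A=G^{000}_A$. If $X\subseteq G$ is $A$-definable and finitely many left translates of $X$ cover $G$, then $G^{00}_A\subseteq(X^{-1}X)^2$.
\end{cor}

\begin{proof}
Let $\Theta$ be the set of elements $g_0^{-1}g_1$, where $(g_i)$ is an $A$-indiscernible sequence in $G$. It is symmetric and type-definable, and it generates $G^{000}_A$ (see \cite{GN08}). Following \cite{GN08}, add a sort $Y$ with a regular right action of $G$. The resulting theory is interpretable in the original one, so it is $\NSOP_n$.

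Fix $y\in Y$. Automorphisms over $A$ of the old sorts extend to automorphisms fixing $y$, and each map $yg\mapsto yhg$ is an automorphism over the old sorts. So if $g\in\Theta$, then $(y,yg)$ begins an $A$-indiscernible sequence. Conversely, if $(yg_i)$ is $A$-indiscernible, then the elements $g_i^{-1}g_j$, $i<j$, have the same type over $A$. Extracting an indiscernible sequence from $(g_i)$ shows that $g_0^{-1}g_1\in\Theta$. Theorem \ref{gcompact} now gives $G^{000}_A=\Theta^2$. This is type-definable, so it equals $G^{00}_A$.

Finally, two terms of any indiscernible sequence in $G$ lie in the same left translate of $X$. So $\Theta\subseteq X^{-1}X$.
\end{proof}

For longer polygons, the flexibility requirement in Definition \ref{relation} can be dropped. The result is an independence theorem for the bounds of Lascar and Poizat themselves.

\begin{cor}\label{bounds}
Let $T$ be $\NSOP_n$, and let $k\geq n(n-1)$. Over any set, every $k$-gon with lean sides closes.
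\end{cor}

\begin{proof}
Cut the $k$-gon into $n$ consecutive arcs, each with at least $n-1$ sides. For $j\in\mathbb{Z}/n\mathbb{Z}$, let $d_j$ be the first entry of the first side of the $j$th arc. By Lemma \ref{existence}, choose $d_j'\equiv^L_A d_{j+1}$ with $d'_j\ind_A d_j$. The $j$th arc and the side $(d'_j,d_j)$ form a polygon, which closes by Lemma \ref{close}. The sides $(d_j',d_j)$, in decreasing order of $j$, form an $n$-gon, which also closes. Use Lascar strong automorphisms to move each of the first $n$ closed polygons onto the corresponding side of the last one. The arcs then join up to close the original $k$-gon.
\end{proof}

\section{Open questions}

Over a model, the proof of Theorem \ref{independence} shows that $n$ lean sides are enough in Corollary \ref{bounds}. We do not know whether this is so over sets.

\begin{question}
In an $\NSOP_n$ theory, does every $n$-gon with lean sides close, over every set?
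\end{question}

The relation of Theorem \ref{independence} is not symmetric in general. One may ask for a symmetric relation in its place, giving up condition (a).

\begin{question}
For $n\geq4$, does every $\NSOP_n$ theory have a symmetric invariant relation satisfying (b), (c) and (d) of Theorem \ref{independence}?
\end{question}

Finally, the theory $T^\circ$ has continuum many types of pairs, and the construction makes essential use of this.

\begin{question}
Is every countably categorical $\NSOP$ theory G-compact?
\end{question}

\begin{thebibliography}{99}

\bibitem{BYC14} I. Ben Yaacov and A. Chernikov, \emph{An independence theorem for $\mathrm{NTP}_2$ theories}, J. Symb. Log. 79 (2014).

\bibitem{CLPZ01} E. Casanovas, D. Lascar, A. Pillay and M. Ziegler, \emph{Galois groups of first order theories}, J. Math. Log. 1 (2001).

\bibitem{Che26} A. Chernikov, \emph{$\SOP_2=\SOP_3$}, arXiv:2608.13291.

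\bibitem{CP12} A. Conversano and A. Pillay, \emph{Connected components of definable groups and o-minimality I}, Adv. Math. 231 (2012).

\bibitem{DKR22} J. Dobrowolski, B. Kim and N. Ramsey, \emph{Independence over arbitrary sets in $\NSOP_1$ theories}, Ann. Pure Appl. Logic 173 (2022).

\bibitem{Ell69} R. Ellis, \emph{Lectures on Topological Dynamics}, Benjamin, 1969.

\bibitem{GN08} J. Gismatullin and L. Newelski, \emph{G-compactness and groups}, Arch. Math. Logic 47 (2008).

\bibitem{Hru19} E. Hrushovski, \emph{Definability patterns and their symmetries}, arXiv:1911.01129.

\bibitem{Hru20} E. Hrushovski, \emph{Beyond the Lascar group}, arXiv:2011.12009.

\bibitem{HKP} E. Hrushovski, K. Krupi\'nski and A. Pillay, \emph{On first order amenability}, arXiv preprint, 2020.

\bibitem{HP11} E. Hrushovski and A. Pillay, \emph{On NIP and invariant measures}, J. Eur. Math. Soc. 13 (2011).

\bibitem{KR20} I. Kaplan and N. Ramsey, \emph{On Kim-independence}, J. Eur. Math. Soc. 22 (2020).

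\bibitem{Kim98} B. Kim, \emph{A note on Lascar strong types in simple theories}, J. Symb. Log. 63 (1998).

\bibitem{KP97} B. Kim and A. Pillay, \emph{Simple theories}, Ann. Pure Appl. Logic 88 (1997).

\bibitem{KPR18} K. Krupi\'nski, A. Pillay and T. Rzepecki, \emph{Topological dynamics and the complexity of strong types}, Israel J. Math. 228 (2018).

\bibitem{Las82} D. Lascar, \emph{On the category of models of a complete theory}, J. Symb. Log. 47 (1982).

\bibitem{LP79} D. Lascar and B. Poizat, \emph{An introduction to forking}, J. Symb. Log. 44 (1979).

\bibitem{Mut22a} S. Mutchnik, \emph{On $\NSOP_2$ theories}, arXiv:2206.08512.

\bibitem{Mut22b} S. Mutchnik, \emph{Conant-independence and generalized free amalgamation}, arXiv:2210.07527.

\bibitem{Mut24} S. Mutchnik, \emph{An $\NSOP_1$ theory without the existence axiom}, arXiv preprint, 2024.

\bibitem{Mut26} S. Mutchnik, \emph{Some applications of the real strict order property hierarchy}, arXiv:2606.28740.

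\bibitem{Rze} T. Rzepecki, \emph{Hereditary G-compactness}, arXiv:1812.08081.

\bibitem{She96} S. Shelah, \emph{Toward classifying unstable theories}, Ann. Pure Appl. Logic 80 (1996).

\end{thebibliography}

\end{document}
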